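# Recurrence of reflected Brownian motion in an orthant is undecidable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that in every sufficiently large fixed dimension, no algorithm decides whether a semimartingale reflecting Brownian motion in the orthant is positive recurrent or transient. Global stability of its fluid model is also undecidable. This proves two conjectures of Gamarnik and Katz. The region of positive recurrence is not semialgebraic, so the classification known in dimensions at most three has no analogue in general. Even the leading order of the Green's function, which Harrison's problem asks for, cannot be computed in high dimension.

## 1. Introduction

Let $\mu\in\mathbb R^d$, let $\Sigma$ be positive definite, and let $R$ be a *completely-$\mathcal S$* matrix: every principal submatrix maps some positive vector to a positive vector. The semimartingale reflecting Brownian motion (SRBM) with data $(\Sigma,\mu,R)$ satisfies
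$$
Z(t)=Z(0)+W(t)+\mu t+RY(t)\in\mathbb R_+^d. \tag{1}
$$
Here $W$ is a centered Brownian motion with covariance $\Sigma$. Each $Y_i$ is continuous and nondecreasing, starts at $0$, and increases only when $Z_i=0$.

A *fluid path* is a solution of (1) with $W=0$. The pair $(\mu,R)$ is *globally stable* if every fluid path tends to $0$. We call the SRBM *transient* if, from every starting point, $|Z(t)|\to\infty$ almost surely and the Green measure $\mathbb E\int_0^\infty 1_{\{Z(t)\in\cdot\}}\,dt$ is finite on compact sets.

Ernst and Franceschi [EF] solved Harrison's problem of finding the asymptotics of the Green's function in a half-plane. Harrison's aim was to understand SRBM in a quadrant through the simpler processes attached to its faces. The quadrant is now well understood [DM, FK, F]. In higher dimension, this program first meets a more basic open problem: to decide whether the process has a stationary distribution, or a finite Green's function, at all.

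### Previous results

- For Harrison–Reiman matrices, positive recurrence is equivalent to $R^{-1}\mu<0$ (Harrison and Williams [HW]).
- Global stability implies positive recurrence (Dupuis and Williams [DW]). The converse fails in dimension six (Bramson [B]).
- Positive recurrence is characterized by finitely many polynomial conditions on $(\mu,R)$ when $d=2$ (Hobson and Rogers [HR]; El Kharroubi, Ben Tahar and Yaacoubi [EBY]) and when $d=3$ ([EBY]; Bramson, Dai and Harrison [BDH]). Higher dimensions were left open.
- Gamarnik and Katz [GK] proved that, in large fixed dimension, it is undecidable whether the *deterministic* fluid paths from *one prescribed initial state* tend to $0$.

Gamarnik and Katz conjectured that global stability and positive recurrence are also undecidable. They identified two obstacles. Most initial states encode no computation, and a stochastic simulation must be controlled for infinite time.

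### New results

Fix a two-counter machine $M$ for which it is undecidable whether $M$ halts when started with counters $(n,0)$ [Mi].

**Theorem 1.** There are integers $d_0,\beta\ge2$ such that, for every $d\ge d_0$, there is a curve $q\mapsto(\mu(q),R(q))$, $q\ge1$, of $d$-dimensional data with the following properties. Its entries are Laurent polynomials with rational coefficients, and every $R(q)$ is completely-$\mathcal S$. For $q=\beta^n$ and every positive definite $\Sigma$:

**(a)** If $M$ halts on $n$, every fluid path is eventually zero and the SRBM is positive recurrent.

**(b)** If $M$ does not halt on $n$, the SRBM is transient and $(\mu,R)$ is not globally stable.

**Corollary 2.** Fix $d\ge d_0$ and $\Sigma$. Consider any one of the following properties: positive recurrence, recurrence, transience, global stability.

1. No algorithm decides the property from rational $(\mu,R)$.
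2. The set of $(\mu,R)$ with the property is not semialgebraic. It is not definable in any o-minimal expansion of the real field, so allowing $\exp$, $\log$, $\arctan$ and real constants in a criterion does not help.

**Corollary 3.** For $d\ge d_0$, consider reflected Brownian motions in $\mathbb R\times\mathbb R_+^d$ with rational data, identity covariance and locally finite Green measure $\Pi$. It is undecidable whether $\Pi([\varrho,\varrho+1]\times[0,1]^d)$ tends to zero or to a positive limit as $\varrho\to\infty$, even given that one of the two occurs.

The half-plane of [EF] is the case $d=1$ of this state space. Our $d_0$ is large, and we make no claim about small dimensions such as $d=4$.

### Tools and credit

Besides [Mi] and standard stochastic calculus, we use three results.

- For completely-$\mathcal S$ matrices, the SRBM exists, is unique in law, and is a Feller continuous strong Markov process [TW].
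- Global stability implies positive recurrence, with a unique stationary law [DW].
- Under global stability, the law of $Z(t)$ converges to the stationary law in total variation [BL]. This is used only for Corollary 3.

The recursion in Section 2 is a variant of Hooper's idea [H]. Its use for global stability of piecewise affine maps, with a Cantor encoding of words, follows Blondel, Bournez, Koiran and Tsitsiklis [BBKT]. Baeumer and Kresin [BK] recently used Hooper-type machines to prove undecidability of stationarity for Hawkes processes. Our clock is a version of the Bernard–El Kharroubi spiral [BE], and a cyclic clock also drives the construction in [GK]. We prove everything we need about these devices.

The main new construction is in Sections 4 and 5. It is a reflection matrix for which *every* fluid path eventually iterates a prescribed piecewise linear map or vanishes. With noise, the error in each iteration is only of the order of the noise.

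## 2. A stack machine

A *configuration* is a tuple of finite or infinite words over a finite alphabet. The words are called stacks, and their tops are on the left. A *rule* $v\to v'$, where $v,v'$ are tuples of finite words, replaces the prefixes $v$ by $v'$. We require any two rules to prescribe different top symbols on some stack. A run stops when no rule applies.

**Proposition 4.** There are machines $T_n$ with seven stacks such that:

1. The alphabet and the list of rules do not depend on $n$, except that some words in the rules begin with a block $1^n$.
2. If $M$ halts on $n$, then $T_n$ has no infinite run from any configuration.
3. Otherwise, $T_n$ has an infinite run of finite configurations $w_0,w_1,\dots$ whose total lengths satisfy $|w_k|=O(\log^2(k+2))$.

**Proof.** Three *work stacks* hold the state and the counters of $M$. A counter with value $c$ is written $1^c\#$. Instructions of $M$ are then rules, and none applies in the halting state. Let $I_n=(\text{initial state},1^n\#,\#)$. With a fourth *history* stack, define four operations.

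- *Open:* push $I_n$ on the work stacks.
- *Close:* pop $I_n$ from them.
- *Step:* apply a rule of $M$ and push its name on the history stack.
- *Undo:* pop a rule name and apply that rule backward.

Two further stacks $A,B$ use the symbol $1$ and three *markers* $\oplus,\ominus,*$. The top of the seventh stack records a mode, $+$ or $-$. It also records which physical stack is currently called $A$, so a rule can exchange $A$ and $B$. The moves are as follows.

| Move | Mode | Condition | Work stacks | New $(A,B)$ | New mode |
|---|---|---|---|---|---|
| 1 | $+$ | $A=1A'$ | Step, Open | $(B,\ \oplus A')$ | $+$ |
| 2 | $+$ | $A$ begins with a marker | unchanged | $(A,B)$ | $-$ |
| 3 | $-$ | $B=1B'$ | Undo, Open | $(B',\ \ominus A)$ | $+$ |
| 4 | $-$ | $B=\oplus B'$ | Close | $(B',\ 1A)$ | $+$ |
| 5 | $-$ | $B=\ominus B'$ | Close | $(1B',\ A)$ | $-$ |
| 6 | $-$ | $B$ begins with $*$ | unchanged | $(1A,\ B)$ | $+$ |

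The machine stops if no move can be carried out. Each move is a finite list of rules, which gives assertion 1.

Let $\alpha,\gamma\in\mathbb N\cup\{\infty\}$ count the leading ones of $A,B$. A *call* is a configuration in mode $+$ in which $B$ begins with a marker and the work stacks begin with $I_n$. Its *budget* is $\alpha$. It *returns* when the same configuration is reached in mode $-$.

Move 1 creates a call of budget $\gamma$. If that call returns, move 4 follows. The net effect is one Step and the transfer of a leading $1$ from $A$ to $B$. Similarly, move 3 creates a call of budget $\gamma-1$. If it returns, move 5 follows, and the net effect is one Undo and the transfer of a leading $1$ from $B$ to $A$.

By induction on $j$, a call of finite budget $j$ either stops or returns. Unless it stops, it makes $j$ Steps from $I_n$, with subcalls of budgets $0,\dots,j-1$. It then makes move 2 and undoes the Steps, with subcalls of budgets $j-1,\dots,0$.

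*Assertion 2.* Suppose $M$ halts after $J$ steps. A call of budget greater than $J$, including $\infty$, then leads to a stop. Suppose an infinite run exists. All its calls have budget at most $J$ and return.

Start at any configuration of this run. In mode $+$, ones are transferred to $B$ until $\alpha=0$, and move 2 follows. In mode $-$, ones are transferred to $A$ until $\gamma=0$. The bound on budgets makes both processes finite and gives
$$
\alpha+\gamma\le J+1\ \text{ in mode }+,\qquad \gamma\le J+1\ \text{ in mode }-. \tag{2}
$$
Thus we reach mode $-$ with $\gamma=0$ and with $j=\alpha+\gamma$ unchanged. The next move must be 4, 5 or 6. After move 4 or 6, the mode is $+$ and $\alpha+\gamma\ge j+1$. After move 5, the mode is $-$, $\gamma=j$ and $\alpha\ge1$. In each case (2) forces $j\le J+1$, and $\alpha+\gamma$ has strictly increased. Repeating the argument gives a contradiction.

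*Assertion 3.* Start in mode $+$ with $A=B=*$, work stacks $I_n$, and empty history. If $M$ does not halt, the induction above shows that all calls return. Move 6 therefore produces successive calls of budgets $0,1,2,\dots$.

A call of budget $j$ contains calls of every smaller budget, so it takes at least $2^j$ moves. It has at most $j+1$ nested levels, and each level adds $O(j+1)$ symbols, for fixed $n$. This gives the length bound. ∎

## 3. A piecewise linear map

A *circuit* with inputs $x\in\mathbb R^9$ and $\kappa\in\mathbb R$ is a list of gates
$$
g_i=\Big(\sum_{j<i}c_{ij}g_j+\sum_{l=1}^9b_{il}x_l+e_i\kappa\Big)^+,\qquad 1\le i\le p. \tag{3}
$$
Its output $F(x,\kappa)$ consists of nine designated gates, $F_l=g_{o(l)}$. The map $F$ is Lipschitz. Write $x=(u,h,y)$ with $y\in\mathbb R^7$, and fix $\lambda=1+10^{-6}$.

**Proposition 5.** There are an integer $\beta$ and a circuit whose coefficients are rational Laurent polynomials in $q$, with the following properties when $q=\beta^n$. For all $x$ and all $\kappa\ge0$, we have $0\le F_l(x,\kappa)\le\kappa$. Moreover:

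**(a)** If $M$ halts on $n$, there is an $N$ such that every sequence $x_{k+1}=F(x_k,\kappa_k)$ with $x_0\ge0$ and $\kappa_k\ge0$ has $x_k=0$ for all $k\ge N$.

**(b)** Otherwise there is $x_*=(1,\frac12,y_*)\in(0,1]^9$ with the following property. Given $K$, let $U$ be sufficiently large and put $U_k=U\lambda^k$. Suppose that $|x_0-Ux_*|_\infty\le1$ and that, for all $k<m$,
$$
\kappa_k\ge3u_k,\qquad |x_{k+1}-F(x_k,\kappa_k)|_\infty\le KU_k^{2/3}.
$$
Then $U_k/2\le u_k\le3U_k/2$ for all $k\le m$. The threshold for $U$ does not depend on $m$.

**Proof.** Identify the alphabet with $\{0,\dots,b-1\}$ and set $\beta=2b+1$. For a symbol $c$, let $\varphi_c(z)=(2c+1+z)/\beta$. The intervals $\varphi_c([0,1])$ lie in $(0,1)$ and are at least $1/\beta$ apart. For a word, put $\varphi_{c_1\cdots c_k}=\varphi_{c_1}\circ\cdots\circ\varphi_{c_k}$. Tuples of words act coordinatewise.

A rule $\nu:v\to v'$ of $T_n$ determines a box and an affine map,
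$$
D_\nu=\varphi_v([0,1]^7)=\prod_i[a_{\nu i},a'_{\nu i}],\qquad \varphi_{v'}\circ\varphi_v^{-1}.
$$
Let $\Phi_\nu(u,y)$ be the linear map that equals this affine map at $u=1$. Distinct boxes are at least $1/\beta$ apart.

The map $\varphi_{1^n}$ is the homothety of ratio $1/q$ about a fixed rational point. Hence all the coefficients above are Laurent polynomials in $q$, and $\Phi_\nu(1,\cdot)=O(q)$ on the unit cube. Define
$$
\Delta_\nu(u,y)=\sum_i\big[(a_{\nu i}u-y_i)^++(y_i-a'_{\nu i}u)^+\big],\qquad \Delta=\min_\nu\Delta_\nu,
$$
$$
\psi_i(u,y)=\min\Big\{u,\ \max_\nu\big(\Phi_{\nu,i}(u,y)-\Lambda q\,\Delta_\nu(u,y)\big)^+\Big\}.
$$
For a sufficiently large integer $\Lambda$, independent of $n$, the continuous map $\Psi=\psi(1,\cdot):\mathbb R^7\to[0,1]^7$ equals $\Phi_\nu(1,\cdot)$ on each $D_\nu$.

Define $F$ by applying $z\mapsto(\min\{z,\kappa\})^+$ to each coordinate of
$$
\lambda\Big(\min\{u,4h\},\ \ \min\{h,\,u,\,4h-u,\,\kappa-2u\}-\Delta(u,y),\ \ \psi(u,y)\Big). \tag{4}
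$$
Since $\max\{z,z'\}=z+(z'-z)^+$, this is a circuit of the required form, and its size does not depend on $n$.

*(a)* Give each $z\in[0,1]$ an address: the longest finite or infinite word all of whose finite prefixes $w$ satisfy $z\in\varphi_w([0,1])$. The address of $\varphi_w(z)$ is $w$ followed by the address of $z$. A $\Psi$-orbit that stays in $\bigcup_\nu D_\nu$ would therefore give an infinite run of $T_n$. There is no such run. By compactness, there are $N_0$ and $\eta>0$ with
$$
\sum_{k<N_0}\Delta(1,\Psi^k(y))\ge\eta\qquad\text{for all }y\in[0,1]^7.
$$

If $h_{k+1}>0$, then (4) gives $h_k>0$, $4h_k>u_k>0$ and $\kappa_k>2u_k$. Truncation at $\kappa_k$ then has no effect, and
$$
u_{k+1}=\lambda u_k,\qquad \frac{y_{k+1}}{u_{k+1}}=\Psi\Big(\frac{y_k}{u_k}\Big),\qquad
\frac{h_{k+1}}{u_{k+1}}\le\min\Big\{1,\frac{h_k}{u_k}\Big\}-\Delta\Big(1,\frac{y_k}{u_k}\Big).
$$
So, from $k=1$ on and while $h$ stays positive, the ratio $h/u$ is at most $1$ and loses at least $\eta$ every $N_0$ steps. Hence $h_k=0$ after a bounded number of steps. Then $u_{k+1}=h_{k+1}=0$ and $x_{k+2}=0$. Finally, $F(0,\kappa)=0$.

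*(b)* Take the run $(w_k)$ of Proposition 4, and let $y_*=\varphi_{w_0}(\frac12,\dots,\frac12)$. Put
$$
\zeta_k=\varphi_{w_k}^{-1}(y_k/u_k),\qquad \chi_k=(u_k/U_k,\ h_k/u_k,\ \zeta_k).
$$
Initially $\chi_0$ is within $O(1/U)$ of $(1,\frac12,\dots,\frac12)$. While $\chi_k$ is within sup-distance $1/6$ of this point, $y_k/u_k$ lies in the box of the rule that applies to $w_k$. Formula (4) then gives
$$
F(x_k,\kappa_k)=\lambda\big(u_k,\ h_k,\ u_k\varphi_{w_{k+1}}(\zeta_k)\big).
$$
Consequently
$$
|\chi_{k+1}-\chi_k|_\infty=O\big(\beta^{|w_{k+1}|}\,U^{-1/3}\lambda^{-k/3}\big).
$$
Since $|w_k|=O(\log^2(k+2))$, these bounds sum to $O(U^{-1/3})$. For large $U$, the vector $\chi_k$ never leaves the stated neighborhood. ∎

## 4. The reflection matrix

Fix
$$
a=1-10^{-6},\qquad \varepsilon=\delta=1/100.
$$
There are $d_0=p+30$ coordinates, in the order
$$
V_1,\dots,V_9;\quad C_1,C_2,C_3;\quad G_1,\dots,G_p;\quad H_1,\dots,H_9;\quad P_1,\dots,P_9.
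$$
The clock $C$ spirals inward unless it is fed by the data. The coordinates $G$ evaluate the circuit once per turn, and $H$ stores the output. The coordinates $P,V$ pass that output back to $G$ at bounded speed.

Write $\tau_j$ for the pushing process of $C_j$, with indices modulo 3. Write $Y^{V_l}$, $Y^{G_i}$, and so on for the others. Put
$$
S_l(t)=Y^{V_l}(t)-t,\qquad E_1=\varepsilon S_1,\qquad E_2=E_3=0,
$$
$$
f_i(t)=\sum_{j<i}c_{ij}G_j(t)-\sum_lb_{il}S_l(t)+\delta e_it.
$$
The system is
$$
\begin{aligned}
dV_l&=dY^{P_l}-2\,dt+d\xi^{V_l}+dY^{V_l},\\
dC_j&=-dt+(1+a)\,d\tau_{j+1}+dE_j+d\xi^{C_j}+d\tau_j,\\
dG_i&=df_i+2\ell_i\,dC_3-160\ell_i\,d\tau_3+d\xi^{G_i}+dY^{G_i},\\
dH_l&=-dG_{o(l)}-L\,d(\tau_1+\tau_2)+d\xi^{H_l}+dY^{H_l},\\
dP_l&=dH_l-dt+d\xi^{P_l}+dY^{P_l},
\end{aligned}\tag{5}
$$
where $\xi$ is the noise. Choose $\ell_1,\dots,\ell_p,L$ successively as monomials in $q$ with integer coefficients such that, for $q\ge1$,
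$$
\ell_i\ge1+700\sum_{j<i}|c_{ij}|\ell_j+\sum_l|b_{il}|+|e_i|,\qquad L\ge20\big(1+700\max_i\ell_i\big). \tag{6}
$$

System (5) has the form $dZ=Q\,dZ+\mu_0\,dt+R_0\,dY+d\xi$, with $Q$ strictly lower triangular. It is therefore (1) with
$$
R=(I-Q)^{-1}R_0,\qquad \mu=(I-Q)^{-1}\mu_0,\qquad \xi=(I-Q)W.
$$
The entries of $\mu$ and $R$ are Laurent polynomials in $q$.

No $dV_l$ occurs on a right-hand side of (5). Successive substitution thus shows that $R$ has unit diagonal. Its only nonzero entries above the diagonal are $1$ in the positions $(V_l,P_l)$ and $1+a$ in the clock block. These are positive, so every principal submatrix maps $(1,z,z^2,\dots)$ to a positive vector when $z$ is large. Hence $R$ is completely-$\mathcal S$.

## 5. Pathwise analysis

Fix $q=\beta^n$. Consider any solution of (5) with continuous $\xi$ satisfying $|\xi(t)|_\infty\le\omega(t)$, where $\omega$ is nondecreasing. We never assume uniqueness of solutions.

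Write $f[s,t]=f(t)-f(s)$. The symbol $O(\omega)$ denotes a quantity bounded by a constant times $\omega$, evaluated at the latest time involved. The constant depends only on $n$. When $\omega=0$, all such terms vanish.

Each line of (5) has the form $dz=dX+dy$, where $y$ is the pushing process of the coordinate $z$. Call $X$ the *input* of $z$. The one-dimensional Skorokhod formula gives
$$
z(t)=\max\Big\{z(s)+X[s,t],\ \sup_{s\le t'\le t}X[t',t]\Big\},\qquad y[s,t]\le\sup_{s\le t'\le t}\big(-X[s,t']\big). \tag{7}
$$
In particular, for $c,b\ge0$,
$$
X[t',t]\le b-c(t-t')\ \text{ for all }t'\in[s,t]\quad\Longrightarrow\quad z(t)\le\big(z(s)-c(t-s)\big)^++b. \tag{8}
$$

### 5.1. Speed bounds

Call $f$ *$\ell$-tame* if $|f[s,t]|\le\ell(t-s)+O(\omega)$ for all $s\le t$. Put $\rho=C_1+C_2+C_3$.

**Lemma 6.** We have $|S_l[s,t]|\le t-s+2\omega(t)$. The functions $\tau_j$, $C_j$, $\rho$, $f_i$, $G_i$ are tame with constants $2$, $3$, $9$, $\ell_i$, $700\ell_i$ respectively.

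**Proof.** Since $Y^{P_l}$ is nondecreasing, (7) gives $0\le Y^{V_l}[s,t]\le2(t-s)+2\omega(t)$. This proves the first claim. Since $\tau_{j+1}$ is nondecreasing, (7) also gives $0\le\tau_j[s,t]\le(1+\varepsilon)(t-s)+O(\omega)$. The bounds for $C_j$ and $\rho$ follow from (5).

Now use induction on $i$. By (6), $f_i$ is $\ell_i$-tame. The input of $G_i$ is then $327\ell_i$-tame. By (7), so is its pushing process. ∎

### 5.2. The clock

Let $\theta>0$ be a sufficiently small constant. A time $\sigma$ is a *start of type $j$*, with *amplitude* $r$, if
$$
C_j(\sigma)\le\omega(\sigma),\qquad C_{j-1}(\sigma)\le4\omega(\sigma),\qquad r=C_{j+1}(\sigma)>0,\qquad \omega(\sigma+2r)\le\theta r. \tag{9}
$$
Its *phase* is $[\sigma,\sigma']$, where $\sigma'$ is the next zero of $C_{j+1}$.

**Lemma 7.** For $s\le t$ in this phase, $C_j(t)\le4\omega(t)$ and
$$
\begin{aligned}
\tau_{j\pm1}[s,t]&=O(\omega),\\
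\tau_j[s,t]&=t-s-E_j[s,t]+O(\omega),\\
C_{j+1}[s,t]&=-(t-s)+E_{j+1}[s,t]+O(\omega),\\
C_{j-1}[s,t]&=a(t-s)+\big(E_{j-1}-(1+a)E_j\big)[s,t]+O(\omega).
\end{aligned}\tag{10}
$$
The length of the phase, the value $r'=C_{j-1}(\sigma')$, and all values of $\rho$ on the phase lie in $[0.9r,1.1r]$. Moreover,
$$
r'=ar+\big(aE_{j+1}-(1+a)E_j+E_{j-1}\big)[\sigma,\sigma']+O(\omega). \tag{11}
$$
If $\omega(\sigma'+2r')\le\theta r'$, then $\sigma'$ is a start of type $j+1$ with amplitude $r'$.

**Proof.** On the phase, $\tau_{j+1}$ is constant. By Lemma 6, the input of $C_j$ therefore has increments at most $3\omega$. Thus $C_j\le4\omega$, and its equation gives the formula for $\tau_j$.

The input of $C_{j-1}$ now has increments equal to the right side of the last line of (10). These are at least $-O(\omega)$, so (7) gives $\tau_{j-1}[s,t]=O(\omega)$. The rest of (10) follows from (5).

For small $\theta$, the formula for $C_{j+1}$ forces $\sigma'<\sigma+2r$. Hence all errors are $O(\theta r)$, and
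$$
\sigma'-\sigma=r+E_{j+1}[\sigma,\sigma']+O(\omega).
$$
This gives (11). The numerical bounds follow because $E_1$ is $0.01$-tame. The last assertion is immediate from (9). ∎

Call $t$ *dead* if $C(t)=0$. A *chain* is a sequence of consecutive phases.

**Lemma 8.** Let $\xi=0$ and $\omega=0$. Some time is a start or is dead. Take this time as $0$. Then every nondead time lies in a phase, and distinct phases have disjoint interiors. Every maximal chain is infinite in the forward direction. It either begins at $0$, or is also infinite backward and accumulates there at a dead time.

**Proof.** While all the $C_j$ are positive, each decreases at rate at least $1-\varepsilon$. So $C$ reaches $\partial\mathbb R_+^3$ and stays in it.

At a nonzero boundary point $C(s)$, some $j$ has $C_j(s)=0<C_{j+1}(s)$. The proof of (10) did not use the bound on $C_{j-1}(\sigma)$. It therefore shows that a start occurs within time $2\rho(s)$.

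Starts are exactly the times at which $C$ is a nonzero point of an axis. By (10), none is interior to a phase. Each start generates an infinite forward chain. Phase lengths are comparable to $\rho$, so this chain either covers all later times or accumulates at a dead time.

Finally, let $t$ be nondead. If no dead time precedes it, the chain from $0$ covers it. Otherwise, let $t_*$ be the last dead time before $t$. Letting $s\downarrow t_*$ above shows that starts accumulate at $t_*$ from the right. Those before $t$ all belong to one chain, which covers $t$. ∎

From now on we treat two settings together.

- **(F)** The fluid setting of Lemma 8, with arbitrary initial values of $V,G,H,P$.
- **(N)** We have $\omega\ge1$, and time $0$ is a start of type 1 with amplitude $r$. All coordinates of $G(0),P(0),V(0)$ are at most $1$, and $H_l(0)\le\delta r$. Time is restricted to a finite chain beginning at $0$.

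The constants in $O(\omega)$ do not depend on the initial state or on the length of the chain. Call $t$ *$j$-settled* if it is dead or lies in the closed second half of a phase of type $j$.

**Lemma 9.** If $t$ is $j$-settled, then $\tau_j[s,t]\ge(t-s)/20-O(\omega)$ for all $s\in[0,t]$.

**Proof.** Dead times occur only in (F), where all functions are Lipschitz by Lemma 6 and (7). At almost every dead time $\dot C=0$, so $\dot\tau_i+(1+a)\dot\tau_{i+1}=1-\dot E_i$ for each $i$. Solving these three equations gives
$$
\dot\tau_j\ge(2+a)^{-1}-\varepsilon\ge1/4.
$$

Charge each phase of another type that meets $(s,t)$ to the next phase of type $j$. At least half of that next phase lies in $[s,t]$. It is charged at most twice, and by Lemma 7 each phase charged to it is at most twice as long. So the nondead part of $[s,t]$ has measure at most nine times that of its type-$j$ part.

Let $I$ be the intersection of $[s,t]$ with a phase of type $j$. If $I$ is at least half of that phase, then (9) and (10) show that $\tau_j$ gains at least $|I|/2$ on $I$. At most one such intersection is shorter, and there the gain is at least $|I|/2-O(\omega)$. Summing proves the claim. ∎

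### 5.3. Simulation

A *cycle* consists of consecutive phases $[t_0,t_1]$, $[t_1,t_2]$, $[t_2,t_3]$ of types $1,2,3$. For a cycle, put
$$
x=H(t_0),\quad x'=H(t_3),\quad r=C_2(t_0),\quad r'=C_2(t_3),\quad \kappa=\delta(t_2-t_0).
$$
Let $u,u'$ be the first coordinates of $x,x'$.

**Proposition 10.** Every cycle in (N), and every cycle beginning sufficiently late in (F), satisfies
$$
x'=F(x,\kappa)+O(\omega),\qquad r'=a^3r+a^2(1+a)\varepsilon u+a\varepsilon u'+O(\omega). \tag{12}
$$

**Proof.** In this proof, *eventually* means "at all times" in (N) and "at all sufficiently large times" in (F). In (F), a phase starting at $\sigma$ has length at most $2(\rho(0)+9\sigma)$. So a phase containing a sufficiently late time has any prescribed number of predecessors, and these also begin late.

*Step 1: old values are erased.* If $t$ is 3-settled, Lemmas 6 and 9 show that the input of $G_i$ satisfies
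$$
X[s,t]\le(7\ell_i-8\ell_i)(t-s)+O(\omega)\qquad(0\le s\le t).
$$
By (8), $G_i(t)\le(G_i(0)-t)^++O(\omega)$. Similarly, (6) gives $H_l(t)\le(H_l(0)-t)^++O(\omega)$ when $t$ is 1- or 2-settled. In (N), such times exceed $H_l(0)$. Therefore, eventually,
$$
G=O(\omega)\ \text{at 3-settled times},\qquad H=O(\omega)\ \text{at 1- and 2-settled times}. \tag{13}
$$
In particular $G(t_0)=O(\omega)$. In the first cycle of (N), this holds by assumption.

*Step 2: the circuit is evaluated.* Up to $O(\omega)$, (10) says that $C_3$ rises at rate at least $1/2$ on $[t_0,t_1]$ and falls at rate at least $1/2$ on $[t_1,t_2]$. Also $C_3(t_0)$, $C_3(t_2)$ and $\tau_3[t_0,t_2]$ are $O(\omega)$.

Since $f_i$ is $\ell_i$-tame, the input $X$ of $G_i$ has increments at least $-O(\omega)$ in the first phase and at most $O(\omega)$ in the second. Hence $\sup_{s\in[t_0,t_2]}X[s,t_2]$ is attained at an endpoint, up to $O(\omega)$. By (7),
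$$
G_i(t_2)=\big(f_i[t_0,t_2]\big)^++O(\omega).
$$
Comparing with (3), by induction on $i$, gives
$$
G_{o(l)}(t_2)=F_l\big(-S[t_0,t_2],\kappa\big)+O(\omega)\le\kappa+O(\omega). \tag{14}
$$

*Step 3: the output is stored.* On $[t_2,t_3]$, the input of $G_i$ has increments at most $O(\omega)$, by (10). By (8), so does $G_i$. The input of $H_l$ has increments $-G_{o(l)}[s,t]+O(\omega)\ge-O(\omega)$, so its pushing process gains only $O(\omega)$. Since $H_l(t_2)=O(\omega)$,
$$
H_l(t)=G_{o(l)}(t_2)-G_{o(l)}(t)+O(\omega),\qquad t\in[t_2,t_3]. \tag{15}
$$
On phases of types 1 and 2, (10) and (8) give $H_l[s,t]\le O(\omega)$.

Lemma 7 gives $\kappa\le2.31\,\delta r$. It also gives $\rho\ge0.9^4r$ on the third phase and on its successor. Together with (13)–(15), and the initial condition in (N), these facts show that eventually
$$
H_l(t)\le4\delta\rho(t)+O(\omega),\qquad H_l[s,t]=O(\omega)\ \text{ within the second half of any phase}. \tag{16}
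$$

*Step 4: the output is fed back.* The input of $P_l$ satisfies $X[s,t]\le H_l(t)-(t-s)+O(\omega)$. By (8), eventually
$$
P_l\le H_l+O(\omega). \tag{17}
$$
By the equation for $P_l$, the input of $V_l$ satisfies
$$
X[s,t]=-(H_l-P_l)[s,t]-(t-s)+O(\omega). \tag{18}
$$
For $s\le t$ in the range where (16) and (17) hold, this is at most
$$
4\delta\rho(s)-(t-s)+O(\omega)\le4\delta\rho(t)-0.64\,(t-s)+O(\omega).
$$
By (8), eventually
$$
V_l\le4\delta\rho+O(\omega). \tag{19}
$$

On a phase of length $T$, both $P_l$ and $V_l$ are thus at most $T/10+O(\omega)$. On its second half, the input of $P_l$ has increments $-(t-s)+O(\omega)$, by (16). So $P_l=O(\omega)$ on the last quarter. By (18), the input of $V_l$ has increments $-(t-s)+O(\omega)$ on that quarter. So $V_l=O(\omega)$ at the end of the phase.

Hence, eventually, $P$ and $V$ are $O(\omega)$ at both endpoints of every phase. Equations (5) give the identity
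$$
S[s,t]=(H-P+V)[s,t]+O(\omega).
$$
Using (13), we obtain
$$
S[t_0,t_1]=-x+O(\omega),\qquad S[t_1,t_2]=O(\omega),\qquad S[t_2,t_3]=x'+O(\omega).
$$
Since $F$ is Lipschitz, (13)–(15) now give the first formula in (12).

Let $r_1,r_2$ be the amplitudes at $t_1,t_2$. Up to $O(\omega)$, formula (11) gives
$$
r_1=ar+(1+a)\varepsilon u,\qquad r_2=ar_1,\qquad r'=ar_2+a\varepsilon u'.
$$
These combine to give the second formula. ∎

## 6. Proof of Theorem 1

It suffices to treat $d=d_0$. For larger $d$, add coordinates with drift $-1$ and an identity block in $R$. The new fluid coordinates vanish in finite time, and the first $d_0$ coordinates of the SRBM still form an SRBM.

### The halting case

Take any fluid path and shift time so that (F) holds. Choose $T$ such that (12) holds, with no error, for all cycles beginning after $T$. By Proposition 5(a), any cycle preceded by $N$ consecutive such cycles has
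$$
x=x'=0,\qquad r'=a^3r. \tag{20}
$$

If no dead time followed $T$, one chain would cover $[T,\infty)$. By (20) and Lemma 7, its total length would be finite. So some $t_*>T$ is dead.

Suppose a later time is not dead. By Lemma 8, it belongs to a chain in $(t_*,\infty)$ that is infinite backward. Every cycle of this chain has $N$ predecessors, so (20) holds for all of them. Going backward, the amplitudes therefore tend to infinity. This is impossible, because the chain accumulates backward at a dead time.

Thus $C=0$ on $[t_*,\infty)$. By (13), (17) and (19), the coordinates $G,H,P,V$ are eventually zero as well. Positive recurrence follows from [DW].

### The nonhalting case

For large $U$, put $U_k=U\lambda^k$ and $\omega(t)=(U+t)^{2/3}$. Let $z_U$ be the state with
$$
C=(0,1000U,0),\qquad H=Ux_*,\qquad G=P=V=0.
$$

**Claim.** For all large $U$, every solution with $|Z(0)-z_U|_\infty\le1$ and $|\xi|_\infty\le\omega$ satisfies $\rho(t)\ge300U$ for all $t\ge0$.

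We construct consecutive cycles starting at times $0=T_0<T_1<\cdots$. Put $x_k=H(T_k)$ and $r_k=C_2(T_k)$. We show by induction that
$$
500U_k\le r_k\le10^5U_k,\qquad U_k/2\le u_k\le3U_k/2. \tag{21}
$$
This holds for $k=0$. All constants below are independent of $k$ and $U$.

Assume (21) up to index $k$. Cycle $i$ lasts at most $4r_i$, so $T_k=O(U_k)$. For large $U$,
$$
\omega(T_k+10r_k)=O(U_k^{2/3})\le\theta r_k/2.
$$
Lemma 7 therefore supplies the next three phases, and (N) holds through their end. Also $\kappa_k\ge\delta r_k\ge3u_k$.

Proposition 10 gives
$$
x_{k+1}=F(x_k,\kappa_k)+O(U_k^{2/3}).
$$
Proposition 5(b) then gives the bound on $u_{k+1}$ in (21). For large $U$, the second formula in (12) yields
$$
0.01\,U_k\le r_{k+1}-a^3r_k\le0.05\,U_k.
$$
Since $3\cdot10^{-6}\le\lambda-a^3\le4\cdot10^{-6}$, this gives the bound on $r_{k+1}$ and completes the induction.

The cycles cover $[0,\infty)$, and $\rho\ge0.9^3r_k\ge300U_k$ on cycle $k$. This proves the claim.

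Now let $Z$ be the SRBM, and let $\mathcal K$ be compact. The process $\xi=(I-Q)W$ is a centered Brownian motion. By the law of the iterated logarithm,
$$
\mathbb P\big(|\xi(t)|_\infty\le(U+t)^{2/3}\text{ for all }t\ge0\big)\longrightarrow1\qquad(U\to\infty).
$$
Take $U$ large, and choose an open ball $\mathcal O$ in the interior of the orthant within sup-distance $1$ of $z_U$. By the claim, from every point of $\mathcal O$ the process avoids $\mathcal K$ forever with probability at least $1/2$.

Each $Z_i$ is a continuous semimartingale with quadratic variation $\Sigma_{ii}t$. By the occupation times formula, $Z$ spends zero Lebesgue time on the boundary. So, from any $z$, it is almost surely in the interior at some deterministic time in $(0,1)$. From there it moves as a nondegenerate Brownian motion with drift until it hits the boundary. Hence
$$
\mathbb P_z(Z(1)\in\mathcal O)>0\qquad\text{for every }z. \tag{22}
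$$
By Feller continuity this probability is lower semicontinuous in $z$, so it has a positive minimum on $\mathcal K$. Thus, for some $c>0$,
$$
\mathbb P_z\big(Z(t)\notin\mathcal K\text{ for all }t\ge1\big)\ge c\qquad(z\in\mathcal K).
$$

Let $\eta_0$ be the first hitting time of $\mathcal K$, and let $\eta_{k+1}$ be the first hitting time at or after $\eta_k+1$. The strong Markov property gives $\mathbb P_z(\eta_k<\infty)\le(1-c)^k$ for every $z$. So the process almost surely leaves $\mathcal K$ for good, and the expected time it spends there is at most $1/c$.

The SRBM is therefore transient. By [DW], $(\mu,R)$ is not globally stable. ∎

## 7. Proofs of the corollaries

**Corollary 2.** The rational data $(\mu(\beta^n),R(\beta^n))$ are computable from $n$. By Theorem 1, deciding any of the four properties would decide whether $M$ halts on $n$.

If one of the four parameter sets were definable in an o-minimal structure, its preimage under $q\mapsto(\mu(q),R(q))$ would be a finite union of points and intervals. The halting set of $M$ would then be finite or cofinite, contradicting its undecidability. ∎

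**Corollary 3.** Take the SRBM of Theorem 1 with $\Sigma=I$. Adjoin an independent standard Brownian motion $Z_0$ with drift $1$, and start both at the origin. The Green measure is locally finite because $Z_0$ is transient, and
$$
\Pi\big([\varrho,\varrho+1]\times[0,1]^d\big)=\int_0^\infty\mathbb P\big(Z_0(t)\in[\varrho,\varrho+1]\big)\,\mathbb P\big(Z(t)\in[0,1]^d\big)\,dt.
$$
For $\varrho\ge0$, the first factor is a probability density in $t$. Its mass moves to infinity as $\varrho\to\infty$.

In case (b) of Theorem 1, the second factor tends to $0$. In case (a), it tends to the stationary mass of $[0,1]^d$, by [BL]. That mass is positive, because (22) holds for every interior ball. The limit is therefore positive exactly when $M$ halts on $n$. ∎
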